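\documentclass[11pt]{amsart}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\Sym}{\mathbb{S}}
\newcommand{\Ecal}{\mathcal{E}}
\newcommand{\Dist}{\mathcal{D}}
\newcommand{\Cov}{\mathcal{K}}
\newcommand{\Ebb}{\mathbb{E}}
\newcommand{\ones}{\mathbf{1}}
\newcommand{\tp}{\mathsf{T}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\CUT}{\mathrm{CUT}}
\DeclareMathOperator{\maxq}{maxq}
\DeclareMathOperator{\minq}{minq}
\DeclareMathOperator{\absq}{absq}
\DeclareMathOperator{\fevc}{fevc}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Imag}{Im}
\DeclareMathOperator{\arccosh}{arccosh}
\DeclareMathOperator{\arcsinh}{arcsinh}

\title[Signed Grothendieck covers]{Signed Grothendieck Covers:\\
the Symmetric Grothendieck Constant and\\
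Optimal Approximation of Indefinite Quadratic Programs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the real symmetric Grothendieck constant is exactly
$\pi-1$. This is the largest gap between the maximum absolute value of
a quadratic form on the hypercube and its semidefinite programming
(SDP) relaxation, and it is also the NP-hardness threshold for that
problem. We further show that Nesterov's $2/\pi$ theorem needs no
positive semidefiniteness: for every quadratic function on the
hypercube or on a box, hyperplane rounding recovers in expectation a
$2/\pi$ fraction of the range between the minimum and the maximum.
This fraction is optimal, and it replaces the fraction $2-\pi/2$ of
Nesterov and Ye. Both results follow from one identity, which shows
that the slack of the Goemans--Williamson cover of a correlation
matrix is itself produced by hyperplane rounding. For 2-CSPs with real
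weights and $q$ labels, we show that the corresponding constant is
$\Theta(q/\sqrt{\log q})$.
\end{abstract}

\maketitle

\section{Introduction}

The classical guarantees for hyperplane rounding rest on a sign
condition on the objective. Goemans and Williamson~\cite{GW} assume
that the quadratic form is a graph Laplacian, and Nesterov's $2/\pi$
theorem~\cite{Nes} assumes that it is positive semidefinite. Benedetto
Proen\c{c}a, de Carli Silva, Sato, and Tun\c{c}el~\cite{BCST} encode
such conditions by convex cones. They read each guarantee dually as a
\emph{Grothendieck cover}, that is, a nonnegative combination of
integral solutions that dominates the SDP solution. We study the slack
of this cover and prove that it is again a nonnegative combination of
integral solutions. This gives optimal guarantees with no sign
condition at all.

Let $\Sym^n$ be the space of real symmetric $n\times n$ matrices, with
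the trace inner product. The \emph{elliptope} $\Ecal^n$ consists of
the positive semidefinite matrices with unit diagonal. A \emph{sign
tensor} is a matrix $ss^\tp$ with $s\in\{\pm1\}^n$, and $\CUT^n$ is
the convex hull of the sign tensors. For $W\in\Sym^n$, set
\[
  \maxq(W):=\max_{s}s^\tp Ws,\qquad
  \minq(W):=\min_{s}s^\tp Ws,\qquad
  \absq(W):=\max_{s}|s^\tp Ws|,
\]
where $s$ ranges over $\{\pm1\}^n$, and set
$\nu(W):=\max\{\ip WY: Y\in\Ecal^n\}$. Friedland and Lim~\cite{FL}
proved the \emph{symmetric Grothendieck inequality}: there is a
constant $K$ such that
\begin{equation}\label{eq:sym}
  \max_{Y\in\Ecal^n}|\ip WY|\le K\absq(W)
  \qquad\text{for every $n$ and every $W\in\Sym^n$.}
\end{equation}
The least such $K$ is the \emph{symmetric Grothendieck constant}
$K_\gamma$. Grothendieck's inequality~\cite{Gro} is the case in which
$W$ has bipartite support, so $K_\gamma$ is at least the classical
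constant $K_G$. The upper bound in~\cite{FL}, which is the best we
know of, is $\sinh(\pi/2)\approx2.301$. We determine the constant.

\begin{theorem}[Symmetric Grothendieck Theorem]\label{thm:sym}
  We have $K_\gamma=\pi-1$. For each fixed $\kappa>\pi-1$, there is a
  randomized polynomial-time algorithm that, given $W$, returns
  $s\in\{\pm1\}^n$ with $|s^\tp Ws|\ge\absq(W)/\kappa$ with high
  probability (w.h.p.). For each fixed $\kappa\in[1,\pi-1)$,
  approximating $\absq$ within a factor of $\kappa$ is NP-hard under
  Turing reductions.
\end{theorem}

For an indefinite objective, the usual measure of quality compares a
solution with both the best and the worst feasible value. Let $Q$ have
maximum $M$ and minimum $m$ on a set $S$. Call $x\in S$ a
\emph{$\beta$-solution} if
\[
  Q(x)\ge m+\beta(M-m).
\]
Nesterov~\cite{Nes} for the hypercube and Ye~\cite{Ye} for the box
obtained $\beta=2-\pi/2\approx0.429$. This is usually quoted as a
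relative error below $4/7$. We show that the same algorithm attains
the optimal value $2/\pi\approx0.637$.

\begin{theorem}[Indefinite Quadratic Programming Theorem]\label{thm:qp}
  Let $S$ be $\{\pm1\}^n$ or $[-1,1]^n$. For each fixed $\beta<2/\pi$,
  given any polynomial $Q$ of degree at most two, repeated hyperplane
  rounding of the SDP relaxation returns a $\beta$-solution w.h.p.\ in
  polynomial time. For each fixed $\beta\in(2/\pi,1]$, finding a
  $\beta$-solution is NP-hard.
\end{theorem}

In particular, the factor $2/\pi$ holds for every quadratic function
that is nonnegative on the hypercube, even if its SDP relaxation takes
negative values.

Both theorems come from a single identity. For a function $f$ and a
matrix $Y$, write $f[Y]$ for the matrix with entries $f(Y_{ij})$.
\emph{Hyperplane rounding} of $Y\in\Ecal^n$ returns the vector $s$ of
signs of a centered Gaussian vector with covariance $Y$. It
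satisfies~\cite{Gro,GW}
\[
  G(Y):=\Ebb[ss^\tp]=\tfrac2\pi\arcsin[Y]\in\CUT^n.
\]

\begin{theorem}[Main Decomposition Theorem]\label{thm:main}
  Define
  \[
    h(t):=\sin\Bigl(\frac{\pi}{\pi-2}\,(\arcsin t-t)\Bigr)
    \qquad\text{for }t\in[-1,1].
  \]
  For every $Y\in\Ecal^n$, we have $h[Y]\in\Ecal^n$ and
  \begin{equation}\label{eq:main}
    Y=\frac\pi2\,G(Y)-\Bigl(\frac\pi2-1\Bigr)G(h[Y]).
  \end{equation}
\end{theorem}

Nesterov's theorem rests on the fact that $\arcsin[Y]-Y$ is positive
semidefinite. Theorem~\ref{thm:main} places this matrix in the much
smaller cone generated by the sign tensors.

We next return to the framework of~\cite{BCST}. Let $\Dist$ be a
closed convex cone of positive semidefinite matrices that contains
every sign tensor. Let $\Cov\subseteq\Sym^n$ be a closed convex cone
with $\ip WY\ge0$ for all $W\in\Cov$ and $Y\in\Dist$. Say that $X$
\emph{dominates} $Z$ if $\ip{W}{X-Z}\ge0$ for all $W\in\Cov$. A
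\emph{tensor sign cover} for $Z$ is a vector $y\ge0$ such that
$\sum_sy_sss^\tp$ dominates $Z$. Let $\fevc(Z)$ be the infimum of
$\ones^\tp y$ over these covers. Its relaxation $\nu^\circ(Z)$ is the
infimum of all $\mu\ge0$ such that $\mu Y$ dominates $Z$ for some
$Y\in\Dist\cap\Ecal^n$. The algorithms in~\cite{BCST} treat cones
$\Cov$ that are polyhedral or contained in the positive semidefinite
cone, with a factor that depends on $(\Dist,\Cov)$. One factor and one
algorithm serve all of the pairs above.

\begin{theorem}[Universal Covering Theorem]\label{thm:cover}
  For every such pair $(\Dist,\Cov)$, we have
  $\nu^\circ\le\fevc\le\frac\pi2\nu^\circ$. Fix $\eps\in(0,1)$. There
  is a randomized polynomial-time algorithm that, given a feasible
  solution $(\mu,Y)$ for $\nu^\circ(Z)$, returns a tensor sign cover
  $y$ for $Z$ such that $\ones^\tp y\le(\pi/2+\eps)\mu$ w.h.p. The
  algorithm does not access $\Dist$, $\Cov$, or $Z$.
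\end{theorem}

Finally, we consider 2-CSPs with $q$ labels and weights of both signs.
For $x\in[q]^n$, let $e_x\in\{0,1\}^{[n]\times[q]}$ be the incidence
vector of $\{(i,x_i):i\in[n]\}$. The objective is $Q(x)=e_x^\tp We_x$
for a symmetric matrix $W$. Let $\Ecal^{n,q}$ be the set of Gram
matrices of vectors $u_{ia}$ such that, for each $i$, the vectors
$u_{i1},\dots,u_{iq}$ are pairwise orthogonal and sum to a common unit
vector $v_0$. Let $K_q$ be the least constant with
$|\ip WY|\le K_q\max_x|Q(x)|$ for all $n$, all $W$, and all
$Y\in\Ecal^{n,q}$.

\begin{theorem}[Signed 2-CSP Theorem]\label{thm:csp}
  We have $K_q=\Theta(q/\sqrt{\log q})$. Moreover, there are an
  absolute constant $c_0>0$ and a randomized polynomial-time algorithm
  that, given $q\ge2$ and $W$, returns $x\in[q]^n$ with
  \[
    \Ebb[Q(x)]-\min Q\ \ge\ c_0\,\frac{\sqrt{\log q}}{q}
    \Bigl(\max_{Y\in\Ecal^{n,q}}\ip WY-\min Q\Bigr).
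  \]
\end{theorem}

As is customary, we describe algorithms with exact real arithmetic,
exact Gaussian samples, and optimal SDP solutions. The slack in the
stated factors absorbs the errors of finite precision.

\subsection*{Additional Related Work}

The closest earlier work is that of Friedland and Lim~\cite{FL}. Their
constant $\sinh(\pi/2)$ is the total weight obtained by expanding
$Y=\sin[\frac\pi2G(Y)]$ in entrywise powers of $G(Y)$. This expansion
also implicitly yields $\beta$-solutions for
$\beta<2/(1+\sinh(\pi/2))\approx0.606$. The positive semidefinite case
goes back to Grothendieck~\cite{Gro} and Rietz~\cite{Rie}. Applying a
sine to the inner products before rounding is Krivine's
idea~\cite{Kri}; we apply it to the slack. Determining the signs of
Taylor coefficients by integrating along a branch cut is a method of
Haagerup~\cite{Haa}. Our lower bounds for the hypercube are short
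reductions from the positive semidefinite case, whose NP-hardness is
due to Bri\"et, Regev, and Saket~\cite{BRS}.

The classical constant $K_G$ behaves differently. Krivine's upper
bound is not sharp~\cite{BMMN}, and recent work shows that the lower
bound of Davie and Reeds is not sharp either~\cite{Hei,JM}. That lower
bound subtracts a multiple of the identity from a projection. For
$K_\gamma$, subtracting a multiple of the identity from a positive
semidefinite matrix turns out to be optimal.

For 2-CSPs with $q$ labels, Culus and Toulouse~\cite{CT} obtained
$\beta$-solutions with $\beta=(2-\pi/2)/(q-1)^2$. A bound of order $q$
for the bilinear form of the problem follows from Grothendieck's
inequality; see~\cite{Duk}. For nonnegative weights and the ordinary
approximation ratio, Kindler, Kolla, and Trevisan~\cite{KKT} obtained
$\Omega((\log q)/q)$. Our lower bound on $K_q$ combines the Hadamard
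cosets of Khot and Vishnoi~\cite{KV} with Beckner's inequality for
imaginary noise~\cite{Bec}. Imaginary noise also underlies K\"onig's
approach to $K_G$, which is discussed in~\cite{BMMN}.

\section{Signed Covers and the Symmetric Grothendieck Inequality}
\label{sec:decomposition}

The analytic content of Theorem~\ref{thm:main} is the following
statement, which is proved in Appendix~\ref{app:coefficients}.

\begin{proposition}\label{prop:coefficients}
  The Taylor series $h(t)=\sum_{k\ge0}h_kt^k$, valid for $|t|<1$, has
  $h_k\ge0$ for every $k$.
\end{proposition}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
  Set $c:=\pi/(\pi-2)$, so that $c(\pi/2-1)=\pi/2$. The function $h$
  is continuous on $[-1,1]$ and $h(1)=1$. By
  Proposition~\ref{prop:coefficients} and monotone convergence,
  $\sum_kh_k=1$. Hence the series converges uniformly to $h$ on
  $[-1,1]$. Every entrywise power of $Y$ lies in $\Ecal^n$ by the
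  Schur product theorem. As $\Ecal^n$ is closed and convex,
  $h[Y]\in\Ecal^n$.

  The function $c(\arcsin t-t)$ increases from $-\pi/2$ to $\pi/2$ on
  $[-1,1]$, so it equals $\arcsin h(t)$. Therefore
  \[
    \Bigl(\frac\pi2-1\Bigr)G(h[Y])
    =\Bigl(\frac\pi2-1\Bigr)\frac{2c}{\pi}\bigl(\arcsin[Y]-Y\bigr)
    =\frac\pi2G(Y)-Y.\qedhere
  \]
\end{proof}

\begin{corollary}\label{cor:rounding}
  For every $W\in\Sym^n$ and $Y\in\Ecal^n$,
  \begin{equation}\label{eq:rounding}
    \ip W{G(Y)}\ge\frac2\pi\ip WY+\Bigl(1-\frac2\pi\Bigr)\minq(W).
  \end{equation}
  Moreover, \eqref{eq:sym} holds with $K=\pi-1$.
\end{corollary}

\begin{proof}
  Take the inner product of \eqref{eq:main} with $W$. Every
  $C\in\CUT^n$ satisfies $\ip WC\ge\minq(W)$ and
  $|\ip WC|\le\absq(W)$. The first fact, applied to $G(h[Y])$, gives
  \eqref{eq:rounding}. The second, applied to both terms, gives
  \eqref{eq:sym}.
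\end{proof}

\section{Approximation Algorithms and Certificates}
\label{sec:algorithms}

A \emph{signed cover} for $Y$ is a pair of vectors $y^+,y^-\ge0$ such
that
\[
  Y=\sum_sy^+_sss^\tp-\sum_sy^-_sss^\tp.
\]
If $Y\in\Ecal^n$, comparing diagonals gives
$\ones^\tp y^-=\ones^\tp y^+-1$. The signed cover in \eqref{eq:main}
may have exponential support. Sampling gives one of polynomial support
that still represents $Y$ exactly.

\begin{proposition}\label{prop:sampling}
  There is a randomized algorithm that, given $Y\in\Ecal^n$ and
  $\eps\in(0,1)$, runs in time polynomial in $n$ and $1/\eps$ and
  returns a signed cover for $Y$. With probability at least $1-1/n$,
  this cover satisfies $\ones^\tp y^+\le\pi/2+\eps$.
\end{proposition}

\begin{proof}
  Take $T$ independent hyperplane roundings of $Y$, and let $C$ be the
  average of their sign tensors. Define $C'$ in the same way from
  $h[Y]$. By Hoeffding's inequality and a union bound, some
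  $T=O(n^4\eps^{-2}\log(2n))$ ensures that, with probability at least
  $1-1/n$, every entry of $C$ and $C'$ is within $\eps/n^2$ of its
  mean. The residual
  \[
    R:=Y-\tfrac\pi2C+\bigl(\tfrac\pi2-1\bigr)C'
  \]
  has zero diagonal. On the event above, \eqref{eq:main} gives
  $\sum_{i<j}|R_{ij}|\le(\pi-1)\eps/2$.

  Fix $i<j$. For $a,b\in\{\pm1\}$, let $s^{ab}$ have entry $a$ in
  position $i$, entry $b$ in position $j$, and $1$ elsewhere. The
  matrix $\frac14\sum_{a,b}ab\,s^{ab}(s^{ab})^\tp$ has entries $1$ in
  positions $(i,j)$ and $(j,i)$, and $0$ elsewhere. Add $R_{ij}$ times
  this combination to $\frac\pi2C-(\frac\pi2-1)C'$, for each $i<j$.
  The result is a signed cover for $Y$. The added positive weight is
  $\frac12\sum_{i<j}|R_{ij}|$, which is at most $\eps$ on the event
  above.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:cover}]
  A cover of weight $\mu$ is $\mu$ times an element of
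  $\CUT^n\subseteq\Dist\cap\Ecal^n$, so $\nu^\circ\le\fevc$. Now let
  $(\mu,Y)$ be feasible for $\nu^\circ(Z)$, and let $(y^+,y^-)$ be a
  signed cover for $Y$. Each $W\in\Cov$ is nonnegative on the sign
  tensors, so
  \[
    \Bigl\langle W,\ \mu\sum_sy^+_sss^\tp-Z\Bigr\rangle
    =\ip W{\mu Y-Z}+\mu\sum_sy^-_s\,s^\tp Ws\ge0.
  \]
  Thus $\mu y^+$ is a tensor sign cover for $Z$, and $y^-$ certifies
  this. The signed cover \eqref{eq:main} gives
  $\fevc\le\frac\pi2\nu^\circ$, and Proposition~\ref{prop:sampling}
  gives the algorithm.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:sym}, algorithmic part]
  Solve the SDPs for $W$ and $-W$ to find $Y\in\Ecal^n$ with
  $|\ip WY|\ge\absq(W)$. Apply Proposition~\ref{prop:sampling} with
  $2\eps<\kappa-(\pi-1)$. Return the vector $s$ that maximizes
  $|s^\tp Ws|$ over the supports of $y^+$ and $y^-$. Then, w.h.p.,
  \[
    \absq(W)\le|\ip WY|
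    \le(\ones^\tp y^++\ones^\tp y^-)\,|s^\tp Ws|
    \le(\pi-1+2\eps)\,|s^\tp Ws|.\qedhere
  \]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:qp}, algorithmic part]
  We may assume that $M>m$ and $\beta>0$. Choose a symmetric matrix
  $W$, indexed by $\{0,\dots,n\}$, whose quadratic form takes the
  value $Q(x_0x)$ at $(x_0,x)$ whenever $x_0=\pm1$. Maximize $\ip WX$
  over positive semidefinite $X$ with $X_{00}=1$, requiring $X_{ii}=1$
  for the hypercube and $X_{ii}\le1$ for the box. An optimal $X$ has
  $\ip WX\ge M$.

  Write $X=DYD$, where $Y\in\Ecal^{n+1}$ and $D$ is diagonal with
  $D_{ii}=\sqrt{X_{ii}}$. For each sign vector $s$, the point $x(s)$
  with coordinates $s_0s_iD_{ii}$ lies in $S$, and
  $Q(x(s))=s^\tp DWDs$. Hence $\minq(DWD)\ge m$. If $s$ is a hyperplane
  rounding of $Y$, then \eqref{eq:rounding} for $DWD$ gives
  \[
    \Ebb[Q(x(s))]\ge\tfrac2\pi M+\bigl(1-\tfrac2\pi\bigr)m.
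  \]
  The ratio $(Q(x(s))-m)/(M-m)$ lies in $[0,1]$ and has mean at least
  $2/\pi$. It is therefore at least $\beta$ with probability at least
  $2/\pi-\beta$. The best of $O(\log n)$ samples is a $\beta$-solution
  w.h.p.
\end{proof}

\section{Tightness and the Hermitian Constant}
\label{sec:tightness}

We use two known facts about positive semidefinite matrices $B\ne0$.
\begin{enumerate}
\item[(F1)] The supremum of $\nu(B)/\maxq(B)$, over all sizes and all
  such $B$, is $\pi/2$. For Hermitian matrices, with complex numbers
  of modulus one in place of signs, it is $4/\pi$. See~\cite{Gro},
  \cite{AN}, and \cite[Section~5]{Pis}.
\item[(F2)] Approximating $\maxq(B)$ within any fixed factor smaller
  than $\pi/2$ is NP-hard~\cite{BRS}.
\end{enumerate}

\begin{proof}[Proof of Theorem~\ref{thm:sym}, remaining parts]
  Corollary~\ref{cor:rounding} gives $K_\gamma\le\pi-1$. Let $B\ne0$
  be positive semidefinite, and set $M:=\maxq(B)$ and
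  $W_\tau:=B-(\tau/n)I$ for $\tau>0$. Since $0\le s^\tp Bs\le M$ on the
  hypercube,
  \begin{equation}\label{eq:shift}
    M-\tau\le\absq(W_\tau)\le\max\{M-\tau,\tau\},
    \qquad
    \nu(W_\tau)=\nu(B)-\tau.
  \end{equation}
  Taking $\tau=M/2$ gives $K_\gamma\ge2\nu(B)/M-1$. By (F1),
  $K_\gamma\ge\pi-1$.

  Now suppose that we can compute $v_\tau$ with
  $\absq(W_\tau)/\kappa\le v_\tau\le\absq(W_\tau)$, where
  $\kappa<\pi-1$. By \eqref{eq:shift},
  \[
    v_\tau>\tau\ \Longrightarrow\ M>2\tau,
    \qquad\qquad
    v_\tau\le\tau\ \Longrightarrow\ M\le(1+\kappa)\tau.
  \]
  Fix a rational $\eta>0$ with $(1+\kappa)(1+\eta)<\pi$. Since
  $\tr B\le M\le n\tr B$, the first case holds for $\tau=\frac14\tr B$,
  and the second holds for all $\tau\ge\frac n2\tr B$. Start from
  $\tau=\frac14\tr B$ and multiply repeatedly by $1+\eta$. After
  $O(\log n)$ steps we find $\tau$ such that
  $2\tau<M\le(1+\kappa)(1+\eta)\tau$. This approximates $M$ within a
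  fixed factor smaller than $\pi/2$, and (F2) applies.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:qp}, hardness part]
  Let $Q(x)=x^\tp Bx$ with $B$ positive semidefinite. Then $m\ge0$,
  and by convexity $M=\maxq(B)$ for both choices of $S$. A
  $\beta$-solution has value in $[\beta M,M]$, and (F2) applies.
\end{proof}

Let $K_\gamma^{\mathbb C}$ be the best constant in the Hermitian
version of \eqref{eq:sym}. In the next result, the upper bound is due
to Friedland and Lim~\cite{FL}. We recall a proof and add the matching
lower bound.

\begin{proposition}\label{prop:complex}
  We have $K_\gamma^{\mathbb C}=8/\pi-1$.
\end{proposition}

\begin{proof}
  Let $Y$ be Hermitian and positive semidefinite with unit diagonal.
  Let $z$ be the vector of phases of a circular complex Gaussian
  vector with covariance $Y$, and set $C:=\Ebb[zz^*]$.
  Haagerup~\cite{Haa} proved that
  $Y_{ij}=\sum_{k\ge0}b_kC_{ij}|C_{ij}|^{2k}$, for universal
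  coefficients with $b_0=4/\pi$, with $b_k\le0$ for $k\ge1$, and with
  $\sum_kb_k=1$. The matrix with entries $C_{ij}|C_{ij}|^{2k}$ equals
  $\Ebb[ww^*]$, where $w$ is the entrywise product of $k+1$ copies of
  $z$ and $k$ copies of $\bar z$, all independent. Hence
  $K_\gamma^{\mathbb C}\le\sum_k|b_k|=8/\pi-1$. The shift
  \eqref{eq:shift} with $\tau=M/2$, together with (F1), gives
  $K_\gamma^{\mathbb C}\ge2\cdot\frac4\pi-1$.
\end{proof}

\section{2-CSP over Larger Alphabets}
\label{sec:csp}

The upper bound in Theorem~\ref{thm:csp} pairs a threshold function of
one Gaussian with a linear function of another. Their expected product
is exactly linear in the correlation, and the threshold gains a factor
of order $\sqrt{\log q}$. The details are in Appendix~\ref{app:csp}.
Here we show that no larger gain is possible for this relaxation.

For functions on $\{\pm1\}^q$ with the uniform probability measure,
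let $\Pi_k$ be the projection onto Fourier level $k$, and let
$T_\omega:=\sum_k\omega^k\Pi_k$. Beckner's two-point inequality and
its tensorization~\cite{Bec} state that
\begin{equation}\label{eq:beckner}
  \|T_{\mathrm i\sqrt{p-1}}\,f\|_{p/(p-1)}\le\|f\|_p
  \qquad\text{for every $f$ and every }1<p\le2.
\end{equation}

\begin{proposition}\label{prop:csp-lower}
  If $q\ge4$ is a power of two, then
  $K_q\ge(q-3)/(\mathrm e^2\sqrt{\ln q})$.
\end{proposition}

\begin{proof}
  The rows of the Walsh--Hadamard matrix form a subgroup of
  $\{\pm1\}^q$ of order $q$. Each coset consists of $q$ pairwise
  orthogonal vectors. Take one variable for each coset, with the
  elements of that coset as its labels. The incidence vector of an
  assignment is then a function $f\colon\{\pm1\}^q\to\{0,1\}$ of mean
  $1/q$.

  Set $r:=1/\sqrt{\ln q}$ and $p:=1+r^2$. Let $W$ be the matrix of the
  quadratic form $\Ebb[f\cdot Af]$, where
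  \[
    A:=\frac1r\Imag T_{\mathrm ir}
    =\sum_{k\text{ odd}}(-1)^{(k-1)/2}r^{k-1}\Pi_k .
  \]
  By H\"older's inequality, \eqref{eq:beckner}, and $1/p\ge1-r^2$,
  every assignment satisfies
  \[
    |\Ebb[f\cdot Af]|\le\frac{\|f\|_p^2}{r}=\frac{q^{-2/p}}{r}
    \le\frac{\mathrm e^2\sqrt{\ln q}}{q^2}.
  \]

  For $z\in\{\pm1\}^q$, let $\bar z$ be the average of the coset of
  $z$, so that $\ip z{\bar z}=\|\bar z\|^2=1$. Let $v_0$ be a unit
  vector orthogonal to $\mathbb R^q$, and set
  $u_z:=(v_0+z-\bar z)/q$. Within a coset these vectors are pairwise
  orthogonal and sum to $v_0$, so their Gram matrix $Y$ is feasible.
  The operator $A$ is self-adjoint of norm one. It annihilates
  constants and fixes linear functions. Applying it coordinatewise,
  we get
  \[
    q^2\ip WY
    =\Ebb\|z\|^2-2\,\Ebb\ip z{\bar z}+\Ebb\ip{\bar z}{A\bar z}
    \ge q-3.\qedhere
  \]
\end{proof}

Duplicating a label preserves the set of objective values. A feasible
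$Y$ extends to the new instance by assigning zero vectors to the
duplicates. Thus $K_q$ is nondecreasing in $q$, and
Proposition~\ref{prop:csp-lower} gives $K_q=\Omega(q/\sqrt{\log q})$.

\section{Concluding Remarks and Future Directions}

Theorem~\ref{thm:main} has a metric reading. Let $\theta$ be the angle
between two unit vectors. Hyperplane rounding of $h[Y]$ separates them
with probability $(\theta-1+\cos\theta)/(\pi-2)$. Thus the geodesic
distance minus half the squared Euclidean distance is an $\ell_1$
metric on every finite subset of a unit sphere.

It also has a reading in terms of sums of squares. Let $Q$ have degree
at most two and satisfy $0\le Q\le1$ on the hypercube. By
\eqref{eq:main}, the SDP relaxation of $\min Q$ has value at least
$1-\pi/2$. By SDP duality, $Q+\pi/2-1$ agrees on the hypercube with a
sum of squares of affine functions. Applying (F1) to
$Q(s)=1-s^\tp Bs/\maxq(B)$ shows that $\pi/2-1$ cannot be decreased.

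Our results give no new bound on $K_G$. We also leave three other
questions open:
\begin{enumerate}
\item[(i)] the best constant in \eqref{eq:sym} when the maximum on the
  right is taken over $[-1,1]^n$ and the diagonal of $Y$ is only
  required to be at most one;
\item[(ii)] the best constant when signs are replaced by unit vectors
  in $\mathbb R^d$, for $d\ge3$;
\item[(iii)] whether some polynomial-time algorithm finds
  $\beta$-solutions for 2-CSPs with $\beta$ of larger order than
  $\sqrt{\log q}/q$. Proposition~\ref{prop:csp-lower} limits only
  guarantees measured against the relaxation $\Ecal^{n,q}$.
\end{enumerate}

\appendix

\section{Nonnegativity of the Taylor Coefficients}
\label{app:coefficients}

\begin{proof}[Proof of Proposition~\ref{prop:coefficients}]
Let $c:=\pi/(\pi-2)$. We use only that
\[
  c(\pi/2-1)=\pi/2
  \qquad\text{and}\qquad
  5/2<c<3.
\]
Write $h=\sin(cu)$, where
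\[
  u(z):=\arcsin z-z
  =\frac{z^3}{6}+\frac{3z^5}{40}+\frac{5z^7}{112}+\frac{35z^9}{1152}
  +\frac{63z^{11}}{2816}+\frac{231z^{13}}{13312}+\cdots.
\]
Since $h$ is odd, it suffices to consider odd $k$.

\smallskip\noindent\emph{The case $k\le13$.}
We have $h=c\bigl(u-\frac{c^2}{6}u^3\bigr)+O(z^{15})$ and
\[
  u(z)^3=\frac{z^9}{216}+\frac{z^{11}}{160}+\frac{439z^{13}}{67200}
  +O(z^{15}).
\]
Hence $h_1=0$ and $h_3,h_5,h_7>0$. For $k\in\{9,11,13\}$, the
coefficient of $z^k$ exceeds $1/100$ in $u$ and is below $1/150$ in
$u^3$. As $c^2/6<3/2$, we get $h_k>0$.

\smallskip\noindent\emph{The case $k\ge15$.}
The principal branch of $\arcsin$ is analytic off the cuts
$(-\infty,-1]$ and $[1,\infty)$. It extends continuously to each side
of each cut, including the endpoints. It maps the upper half-plane
into itself, and its limit from above at $x\ge1$ is
$\pi/2+\mathrm i\arccosh x$. The limit $h(x+\mathrm i0)$ therefore
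satisfies
\begin{equation}\label{eq:jump}
  \Imag h(x+\mathrm i0)
  =\cos\bigl(c(\tfrac\pi2-x)\bigr)\sinh(c\arccosh x)
  =\sin\bigl(c(x-1)\bigr)\sinh(c\arccosh x).
\end{equation}
The limit from below is the complex conjugate of $h(x+\mathrm i0)$.

Apply Cauchy's formula on the disc $|z|<2$ with the two cuts removed.
As $h$ and $k$ are odd, the two cuts contribute equally, and
\begin{equation}\label{eq:cauchy}
  2^kh_k\ \ge\
  \frac2\pi\int_1^2\Imag h(x+\mathrm i0)\Bigl(\frac2x\Bigr)^k\frac{dx}{x}
  \ -\ \sup_{|z|=2,\ z\ne\pm2}|h(z)|.
\end{equation}

We first bound the supremum. By conjugation we may assume that
$\Imag z>0$. Write $\arcsin z=a+\mathrm ib$ with $b>0$. From
$4=|\sin(a+\mathrm ib)|^2=\sin^2a+\sinh^2b$ we get
$\sqrt3\le\sinh b\le2$, so $1<b\le\arcsinh2$. As $0<\Imag z\le2$, it
follows that $|\Imag u(z)|=|b-\Imag z|\le b\le\arcsinh2$. Since
$|\sin w|\le\cosh(\Imag w)$,
\[
  |h(z)|\le\cosh(3\arcsinh2)=17\sqrt5<39.
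\]

We now bound the integral. Since $c<\pi$, the expression
\eqref{eq:jump} is nonnegative on $[1,2]$. For $x\in[5/4,3/2]$, we
have $\pi/6\le c(x-1)\le\pi/2$, so the sine is at least $1/2$. On the
same interval $\arccosh x\ge\ln2$, so
$\sinh(c\arccosh x)\ge\sinh(\frac52\ln2)>5/2$. Also,
$(2/x)^k\ge(2/x)^{15}$. Hence the first term in \eqref{eq:cauchy} is
at least
\[
  \frac2\pi\cdot\frac54\int_{5/4}^{3/2}
  \Bigl(\frac2x\Bigr)^{15}\frac{dx}{x}
  =\frac{5}{2\pi}\cdot\frac{(8/5)^{15}-(4/3)^{15}}{15}
  >\frac34\cdot\frac{1150-75}{15}>53.
\]
Thus $2^kh_k>53-39>0$.
\end{proof}

\section{Rounding for Larger Alphabets}
\label{app:csp}

We use the classical Grothendieck inequality with
$K_G<2$~\cite{Gro,Kri}. For every real matrix $B$ and all vectors
$\varphi_k,\psi_l$ in a real Hilbert space,
\begin{equation}\label{eq:classical}
  \Bigl|\sum_{k,l}B_{kl}\ip{\varphi_k}{\psi_l}\Bigr|
  \le2\max_k\|\varphi_k\|\,\max_l\|\psi_l\|\,\max_{s,s'}|s^\tp Bs'|,
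\end{equation}
where $s$ and $s'$ range over sign vectors.

\begin{proof}[Proof of Theorem~\ref{thm:csp}]
The lower bound on $K_q$ was proved in Section~\ref{sec:csp}. The
upper bound follows from the guarantee of the algorithm, applied to
$W$ and to $-W$. It remains to give the algorithm.

\smallskip\noindent\emph{Normalization.}
By duplicating a label and decreasing $c_0$, we may assume that $q$
exceeds any given absolute constant. By adding a dummy variable, we
may assume that $n\ge2$. Every $Y\in\Ecal^{n,q}$, including each
$e_xe_x^\tp$, satisfies
\[
  Y_{ia,ib}=0\ \ (a\ne b),\qquad
  Y_{ia,ia}=\sum_bY_{ia,jb}\ \ (j\ne i),\qquad
  \sum_{a,b}Y_{1a,2b}=1.
\]
We may therefore assume that the diagonal blocks of $W$ are zero.
Adding a constant to $Q$ does not affect the algorithm below, so we
also assume that $\min Q=0$. Set $M:=\max Q$. Let $Y$ be an optimal
solution of the relaxation, with vectors $u_{ia}$. Then $M\le\ip WY$.

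Let $\Delta\subseteq\mathbb R^{[n]\times[q]}$ be the set of vectors
whose $n$ blocks are probability distributions. For $\xi\in\Delta$,
the number $Q(\xi):=\xi^\tp W\xi$ is the expected objective value when
the labels are drawn independently from these distributions. Thus
$0\le Q(\xi)\le M$. The algorithm constructs three points
$\zeta_0,\zeta_1,\zeta_2\in\Delta$ and draws $x$ from the best of
them. Write $V:=\Ebb[Q(x)]=\Ebb[\max_\ell Q(\zeta_\ell)]$.

\smallskip\noindent\emph{Centering.}
Let $J$ be the projection that subtracts from each block its mean, and
set $W':=JWJ$. Let $\omega\in\Delta$ have all entries $1/q$. Define
$p\in\Delta$ by $p_{ia}:=\|u_{ia}\|^2=\ip{u_{ia}}{v_0}$, and set
$\zeta_0:=(\omega+p)/2$. The mean of $u_{i1},\dots,u_{iq}$ is $v_0/q$,
so
\begin{equation}\label{eq:centering}
  \ip WY=2\omega^\tp Wp-Q(\omega)+\ip{W'}Y
  \le4Q(\zeta_0)+\ip{W'}Y.
\end{equation}

Call a vector \emph{short} if each of its blocks has $\ell_1$ norm at
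most one. If $\xi$ is short, then $J\xi=\alpha-\alpha'$ with
$\alpha,\alpha'\in\Delta$. Indeed, take the positive and negative
parts of each block, and complete each to a distribution by adding a
constant vector. Let $\eta$ also be short, with
$J\eta=\delta-\delta'$ obtained in the same way. Then
\begin{equation}\label{eq:polar}
  \xi^\tp W'\eta
  =2\Bigl[Q\bigl(\tfrac{\alpha+\delta}2\bigr)
  +Q\bigl(\tfrac{\alpha'+\delta'}2\bigr)
  -Q\bigl(\tfrac{\alpha+\delta'}2\bigr)
  -Q\bigl(\tfrac{\alpha'+\delta}2\bigr)\Bigr].
\end{equation}
In particular, $|\xi^\tp W'\eta|\le4M$ for all short $\xi$ and $\eta$.

\smallskip\noindent\emph{Gaussian sampling.}
Set $\sigma_{ia}:=\|u_{ia}\|/\sqrt q$. Then
$\sum_a\sigma_{ia}^2=1/q$ and $\sum_a\sigma_{ia}\le1$. For a standard
Gaussian $N$, choose $t$ with $\Pr(N>t)=q^{-1/4}$, and set
$\tau:=\Ebb[N\mid N>t]=\Theta(\sqrt{\log q})$. Sample a standard
Gaussian vector $g$. Set $g_{ia}:=\ip g{u_{ia}}/\|u_{ia}\|$, with
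$g_{ia}:=0$ if $u_{ia}=0$, and define
\[
  \xi_{ia}:=\sigma_{ia}\,q^{1/4}\,\ones[g_{ia}>t],
  \qquad
  \eta_{ia}:=\sigma_{ia}\,g_{ia}.
\]
If $N,N'$ are jointly Gaussian and standard with correlation $\rho$,
then $\Ebb[N'\mid N]=\rho N$. Hence
$\Ebb[\xi_{ia}\eta_{jb}]=(\tau/q)Y_{ia,jb}$, and
\begin{equation}\label{eq:linear}
  \Ebb[\xi^\tp W'\eta]=\frac\tau q\ip{W'}Y.
\end{equation}

\smallskip\noindent\emph{Truncation.}
For fixed $i$, the variables $g_{ia}$ are independent, because the
vectors $u_{ia}$ are orthogonal. The blocks $\xi_i$ and $\eta_i$ have
expected $\ell_1$ norm at most one. Hoeffding's inequality, and
Gaussian concentration for a $q^{-1/2}$-Lipschitz function, give
\[
  \Pr(\|\xi_i\|_1>2)\le\mathrm e^{-2\sqrt q},
  \qquad
  \Pr(\|\eta_i\|_1>2)\le\mathrm e^{-q/2}.
\]
Obtain $\hat\xi$ and $\hat\eta$ by replacing each block of $\ell_1$
norm greater than two by zero. In $L^2$ of the underlying probability
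space, we have $\|\eta_{ia}\|\le\sigma_{ia}$ and
$\|\hat\xi_{ia}\|\le\sigma_{ia}q^{1/4}$, and also
\[
  \|\xi_{ia}-\hat\xi_{ia}\|\le\sigma_{ia}q^{1/4}\mathrm e^{-\sqrt q},
  \qquad
  \|\eta_{ia}-\hat\eta_{ia}\|\le\sigma_{ia}3^{1/4}\mathrm e^{-q/8}.
\]
The last bound uses Cauchy--Schwarz and $\Ebb[N^4]=3$.

Write
$\xi^\tp W'\eta-\hat\xi^\tp W'\hat\eta
=(\xi-\hat\xi)^\tp W'\eta+\hat\xi^\tp W'(\eta-\hat\eta)$.
Apply \eqref{eq:classical} to the expectation of each term, with
$B_{ia,jb}:=\sigma_{ia}\sigma_{jb}W'_{ia,jb}$. Every vector with
entries $\pm\sigma_{ia}$ is short, so $|s^\tp Bs'|\le4M$ for all sign
vectors. For large $q$, we obtain
\begin{equation}\label{eq:error}
  \bigl|\Ebb[\xi^\tp W'\eta]-\Ebb[\hat\xi^\tp W'\hat\eta]\bigr|
  \le8Mq^{1/4}\bigl(\mathrm e^{-\sqrt q}+3^{1/4}\mathrm e^{-q/8}\bigr)
  \le\frac{\tau M}{2q}.
\end{equation}

\smallskip\noindent\emph{Conclusion.}
Apply \eqref{eq:polar} to the short vectors $\hat\xi/2$ and
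$\hat\eta/2$. Set $\zeta_1:=(\alpha+\delta)/2$ and
$\zeta_2:=(\alpha'+\delta')/2$. Since $Q\ge0$ on $\Delta$, we have
$\hat\xi^\tp W'\hat\eta\le8(Q(\zeta_1)+Q(\zeta_2))$. Combining this
with \eqref{eq:centering}, \eqref{eq:linear}, and \eqref{eq:error}
gives
\[
  \ip WY\le4V+\frac{16q}{\tau}V+\frac M2.
\]
As $M\le\ip WY$, we conclude that $V\ge\ip WY/(8+32q/\tau)$. This is
the stated guarantee.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AN} N. Alon and A. Naor.
Approximating the cut-norm via Grothendieck's inequality.
\emph{SIAM J. Comput.} 35 (2006).

\bibitem{Bec} W. Beckner.
Inequalities in Fourier analysis.
\emph{Ann. of Math.} 102 (1975).

\bibitem{BCST} N. Benedetto Proen\c{c}a, M. K. de Carli Silva,
C. M. Sato, and L. Tun\c{c}el.
Generalized cuts and Grothendieck covers: a primal-dual approximation
framework extending the Goemans--Williamson algorithm.
arXiv preprint, June 2024.

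\bibitem{BMMN} M. Braverman, K. Makarychev, Y. Makarychev, and A. Naor.
The Grothendieck constant is strictly smaller than Krivine's bound.
\emph{Forum Math. Pi} 1 (2013).

\bibitem{BRS} J. Bri\"et, O. Regev, and R. Saket.
Tight hardness of the non-commutative Grothendieck problem.
\emph{Theory Comput.} 13 (2017).

\bibitem{CT} J.-F. Culus and S. Toulouse.
2 CSPs all are approximable within a constant differential factor.
In \emph{Combinatorial Optimization (ISCO)}, 2018.

\bibitem{Duk} D. D. Dukaric.
The Hilbertian tensor norm and entangled two-prover games.
arXiv preprint, 2010.

\bibitem{FL} S. Friedland and L.-H. Lim.
Symmetric Grothendieck inequality.
arXiv:2003.07345, 2020.

\bibitem{GW} M. X. Goemans and D. P. Williamson.
Improved approximation algorithms for maximum cut and satisfiability
problems using semidefinite programming.
\emph{J. ACM} 42 (1995).

\bibitem{Gro} A. Grothendieck.
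R\'esum\'e de la th\'eorie m\'etrique des produits tensoriels
topologiques.
\emph{Bol. Soc. Mat. S\~ao Paulo} 8 (1953).

\bibitem{Haa} U. Haagerup.
A new upper bound for the complex Grothendieck constant.
\emph{Israel J. Math.} 60 (1987).

\bibitem{Hei} S. Heilman.
A lower bound for Grothendieck's constant.
arXiv:2603.22616, 2026.

\bibitem{JM} C. Jones and G. Malavolta.
The Grothendieck constant is strictly larger than Davie--Reeds' bound.
arXiv:2603.30039, 2026.

\bibitem{KV} S. Khot and N. K. Vishnoi.
The Unique Games Conjecture, integrality gap for cut problems and
embeddability of negative-type metrics into $\ell_1$.
\emph{J. ACM} 62 (2015).

\bibitem{KKT} G. Kindler, A. Kolla, and L. Trevisan.
Approximation of non-boolean 2CSP.
arXiv:1504.00681, 2015.

\bibitem{Kri} J.-L. Krivine.
Constantes de Grothendieck et fonctions de type positif sur les
sph\`eres.
\emph{Adv. Math.} 31 (1979).

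\bibitem{Nes} Yu. Nesterov.
Semidefinite relaxation and nonconvex quadratic optimization.
\emph{Optim. Methods Softw.} 9 (1998).

\bibitem{Pis} G. Pisier.
Grothendieck's theorem, past and present.
\emph{Bull. Amer. Math. Soc.} 49 (2012).

\bibitem{Rie} R. E. Rietz.
A proof of the Grothendieck inequality.
\emph{Israel J. Math.} 19 (1974).

\bibitem{Ye} Y. Ye.
Approximating quadratic programming with bound and quadratic
constraints.
\emph{Math. Program.} 84 (1999).

\end{thebibliography}

\end{document}
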